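\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\bf C}}
\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\HH{{\bf H}}
\def\p{{\bf P}}
\def\eps{\varepsilon}
\def\qed{\hfill $\Box$}
\begin{document}

\title{Non-rational symplectic $\Q$-acyclic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Gurjar, Pradeep and Shastri, every smooth $\Q$-acyclic
algebraic surface is rational. We show that the symplectic version of this
theorem is false. There are infinitely many counterexamples of Kodaira
dimension $0$ and at least six of Kodaira dimension $1$. As a consequence, the
Brieskorn spheres $\Sigma(2,3,7)$ and $\Sigma(2,3,13)$, with their canonical
contact structures, bound exact symplectic rational homology balls.
\end{abstract}

\section*{Introduction}

Let $X$ be a smooth complex algebraic surface with $\widetilde H_*(X;\Q)=0$, for
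instance the complement of a rational cuspidal plane curve. Write
$X=V\setminus D$, where $V$ is smooth and projective and $D$ has simple normal
crossings. Then $X$ is affine, and $D$ is a tree of rational curves whose
classes form a basis of $H_2(V;\Q)$. The basic theorem on these surfaces states
that {\it $V$ is rational}. It was proved for $\Z$-acyclic surfaces in
\cite{GuSh}, and in general by Gurjar, Pradeep and Shastri in a series of papers
ending with \cite{GuPr}. For $X$ of log-general type, the rigidity conjecture of
Flenner and Zaidenberg \cite{FlZa1} predicts in addition that $K_V(K_V+D)=0$.
This number governs their classification of cuspidal curves in \cite{FlZa2}; see
\cite{Pe} for later developments.

Both assertions make sense for symplectic manifolds. Rational cuspidal curves
and $\Q$-homology projective planes have been studied symplectically in
\cite{GoSt,JoPa}, and one would like to know how much of the theory of
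$\Q$-acyclic surfaces belongs to symplectic topology.

By a {\it symplectic $\Q$-acyclic pair} $(V,D)$ we mean a closed connected
symplectic $4$-manifold $(V,\omega)$ together with a tree $D$ of embedded
symplectic spheres, meeting transversally and positively, such that
$\widetilde H_*(V\setminus D;\Q)=0$. A {\it Liouville domain} is a compact
manifold with an exact symplectic form $d\lambda$ whose Liouville vector field
points outwards along the boundary. We call the pair {\it convex} if
$V\setminus D$ deformation retracts onto a Liouville domain
$(W,d\lambda=\omega)$. Every algebraic pair is convex.

We write $\det D$ for the determinant of the intersection matrix of $D$. We
write $\kappa(V)$ for the symplectic Kodaira dimension, which depends only on
the oriented diffeomorphism type of $V$ \cite{Li}. It equals $-\infty$ for
rational manifolds. For a minimal $V$ with $K_V^2=0$, it equals $0$ if
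$K_V\cdot[\omega]=0$ and $1$ if $K_V\cdot[\omega]>0$.

\bigskip

\noindent {\bf Theorem.} {\it (a) For every $m\ge 1$ there is a convex
symplectic $\Q$-acyclic pair $(V_m,D_m)$ with
$$\kappa(V_m)=0,\qquad \pi_1(V_m)=\Z/2,\qquad |\det D_m|=m^2 .$$
The manifold $V_1$ is minimal, and $D_1$ consists of ten $(-2)$-spheres with
dual graph $E_{10}$.

\smallskip

\noindent (b) There are six convex symplectic $\Q$-acyclic pairs $(V,D)$, with
pairwise different weighted dual graphs, such that $V$ is minimal and
$$\kappa(V)=1,\qquad \pi_1(V)=\Z/2*\Z/2,\qquad K_V(K_V+D)=1 .$$
Here $D$ consists of nine $(-2)$-spheres and one $(-3)$-sphere. For one of these
pairs $|\det D|=1$.

\smallskip

\noindent (c) In all these examples $\omega$ is a K\"ahler form outside a
compact real hypersurface disjoint from $D$. The domain $W$ carries no Stein
structure.}

\bigskip

\noindent {\bf Remarks.} (1) Thus neither the rationality of $V$ nor the
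equality $K_V(K_V+D)=0$ holds symplectically, even if the spheres of $D$ form a
basis of $H_2(V;\Z)$ modulo torsion. The domains in (a) are pairwise
non-homeomorphic, since $H_1(\partial W;\Z)$ has order $m^2$.

\smallskip

(2) The manifold $V_1$ has the fundamental group, Betti numbers and signature of
an Enriques surface. A configuration $E_{10}$ of $(-2)$-curves exists on certain
Enriques surfaces in characteristic $2$ \cite{CoDo}. By the rationality theorem
it exists on no complex one.

\smallskip

(3) Our construction always produces a non-trivial fundamental group. So it does
not decide the symplectic rationality question for $\Z$-acyclic or Stein
complements, nor the isotopy problem of \cite{GoSt} for plane curves. It makes
no assertion about the rigidity of algebraic pairs. We also do not know whether
$\kappa(V)=2$ can occur.

\bigskip

The theorem bears on a problem in contact topology. For pairwise coprime
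$p,q,r\ge2$, the link $\Sigma(p,q,r)$ of the singularity $x^p+y^q+z^r=0$ is a
homology sphere. Its complex tangencies define the {\it canonical} contact
structure. In connection with Gompf's conjecture that these spheres have no
pseudoconvex embedding in $\C^2$ \cite{Go}, one asks:

\smallskip

\noindent {\it Can a Brieskorn homology sphere be the convex boundary of a
symplectic rational homology ball?}

\smallskip

\noindent The results known to us are all obstructions
\cite{MaTo1,MaTo2,EOT,ACM}. For instance, $\Sigma(2,3,13)$ bounds no
contractible Stein domain \cite{MaTo1}. For the canonical contact structure,
\cite{ACM} leaves only $\Sigma(3,4,5)$, $\Sigma(2,5,7)$ and $\Sigma(2,3,6k+1)$
as candidates. Nevertheless, the answer is positive.

\bigskip

\noindent {\bf Corollary.} {\it The spheres $\Sigma(2,3,7)$ and
$\Sigma(2,3,13)$, with their canonical contact structures, are the boundaries of
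$\Q$-acyclic Liouville domains. The first homology groups of these domains are
$\Z/2$ and $(\Z/2)^2$, respectively.}

\bigskip

A normal surface singularity which has a $\Q$-acyclic Milnor fibre is rational
(see \cite{SSW}). The two singularities in the corollary have geometric genus
$1$ and $2$. Hence this statement, too, fails for symplectic fillings.

\section{Proofs}

We first construct rational surfaces containing a tree of rational curves and,
disjoint from it, one or two cycles of rational curves. We then replace each
cycle by a one-sided real hypersurface, across which a suitable K\"ahler form
extends symplectically. We begin with the local part of the argument.

Let $K\subset\R$ be a real quadratic field with conjugation $\mu\mapsto\mu'$.
Let $M\subset K$ be a lattice of rank two, and let $\theta>1$ be a unit of norm
$1$ with $\theta M=M$. The group $M\rtimes\langle\theta\rangle$ acts freely on
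the product $\HH^2$ of two upper half planes by
$$(z_1,z_2)\mapsto(z_1+\mu,\,z_2+\mu'),\qquad
(z_1,z_2)\mapsto(\theta z_1,\,\theta'z_2).$$
Write $z_j=x_j+iy_j$. Adding one point to the quotient gives a normal surface
singularity. The images of the sets $\{y_1y_2>R\}$ form a basis of its punctured
neighbourhoods \cite[\S2]{Hi}. This is the {\it cusp singularity of type
$(M,\theta)$}; it should not be confused with a cusp of a curve. We call it
{\it symmetric} if
$$\theta=\eps^2,\qquad\mbox{where}\quad \eps\in K,\quad \eps>1,\quad
\eps\eps'=-1,\quad \eps M=M .$$

By a {\it cycle of type $n$} we mean, for $n\ge2$, a cycle of $n$ smooth
rational curves with self-intersections $-(n+2),-2,\dots,-2$. For $n=1$ we mean
a rational curve with one node and self-intersection $-1$.

\bigskip

\noindent {\bf Lemma 1.1.} {\it A cycle of type $n$ on a smooth complex surface
contracts to a symmetric cusp singularity.}

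\bigskip

\noindent {\it Proof.} We use the following facts. Let $(b_j)$ be an
$n$-periodic sequence of integers $\ge2$, not all equal to $2$. Let $(w_j)$ be
the $n$-periodic solution of $w_j=b_j-1/w_{j+1}$ with all $w_j>1$. Then the cusp
singularity of type $(\Z+\Z w_0,\ w_1\cdots w_n)$ is resolved by a cycle of $n$
rational curves with self-intersections $-b_j$. For $n=1$ this means a nodal
curve of self-intersection $2-b_0$ \cite[\S2]{Hi}. Moreover, the cycle with its
self-intersections determines the singularity up to isomorphism \cite{La}.

In our case $b_0=n+2$ and $b_1=\dots=b_{n-1}=2$. Let $\eps>n$ be the positive
root of $\eps^2=n\eps+1$. It has norm $-1$, and $\eps-n=1/\eps$. Put
$$w_j=\frac{\eps-j+1}{\eps-j},\qquad j=1,\dots,n .$$
Then $w_j=2-1/w_{j+1}$ for $1\le j<n$, and
$$w_0:=w_n=1+\eps=(n+2)-1/w_1 .$$
Hence $M=\Z+\Z\eps$, which satisfies $\eps M=M$, and
$w_1\cdots w_n=\eps/(\eps-n)=\eps^2$. \qed

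\bigskip

Given a symmetric cusp singularity, put $G=M\rtimes\langle\eps\rangle$ and
$G_0=M\rtimes\langle\eps^2\rangle$. The group $G$ acts on the half space
$\{(x_1,x_2,u_1,u_2)\in\R^4 : u_1>0\}$. An element $\mu\in M$ translates
$(x_1,x_2)$ by $(\mu,\mu')$, and
$$\eps\cdot(x_1,x_2,u_1,u_2)=(\eps x_1,\ \eps'x_2,\ u_1/\eps,\ u_2/\eps') .$$
This action is free and properly discontinuous, because $M$ acts as a lattice of
translations and $\eps$ translates $\log u_1$. It preserves the form
$$\lambda=u_1\,dx_1+u_2\,dx_2 .$$
Thus the quotient $N$ is a manifold with the exact symplectic form $d\lambda$.

The function $|u_1u_2|$ descends to a proper function on $N$. Its zero set
$\Pi$ is a torus bundle over the circle. Since $\eps'<0$, the element $\eps$
exchanges the two sides of the hyperplane $u_2=0$. Therefore
$$N\setminus\Pi=\{u_1>0,\ u_2>0\}/G_0\ \cong\ \HH^2/G_0,\qquad u_j=1/y_j .
\eqno{(1)}$$
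Put $N_\delta=\{|u_1u_2|<\delta\}$. Under (1), the sets $N_\delta\setminus\Pi$
become the standard punctured neighbourhoods of the singular point. Note that
$$\pi_1(N_\delta)=G,\qquad \pi_1(N_\delta\setminus\Pi)=G_0,\qquad
e(N_\delta)=e(N_\delta\setminus\Pi)=0, \eqno{(2)}$$
where $e$ is the Euler characteristic.

Let now $Z$ be a normal complex surface whose singular points $P_1,\dots,P_k$
are symmetric cusp singularities. Using (1), glue a copy of the corresponding
$N_\delta$ to the smooth locus $Z_{\rm reg}$ at each $P_i$. The result is a
smooth $4$-manifold
$$\widehat Z=Z_{\rm reg}\sqcup\Pi_1\sqcup\dots\sqcup\Pi_k ,$$
with a proper map to $Z$ which collapses $\Pi_i$ to $P_i$. We use the convention
$d^cf=-df\circ J$, and abbreviate ``plurisubharmonic'' to ``psh''.

\bigskip

\noindent {\bf Proposition 1.1.} {\it Let $\varphi$ be a continuous function on
$Z$ which is smooth and strictly psh on $Z_{\rm reg}$. Then there is a smooth
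strictly psh function $\Phi$ on $Z_{\rm reg}$ with the following properties.

\smallskip

\noindent (a) $\Phi=\varphi$ outside arbitrarily small neighbourhoods of the
points $P_i$.

\smallskip

\noindent (b) The form $d^c\Phi$ extends to a smooth $1$-form on $\widehat Z$
whose differential is symplectic.}

\bigskip

\noindent {\it Proof.} We work in a small relatively compact neighbourhood $U$
of a singular point $P$, embedded in an affine space with $P$ at the origin. Let
$r$ be the square of the norm, and let $\psi=-\log(y_1y_2)$. The function $\psi$
is defined on $U\setminus\{P\}$, and by (1)
$$d^c\psi=\frac{dx_1}{y_1}+\frac{dx_2}{y_2}=\lambda,\qquad
dd^c\psi=\sum_{j=1}^2\frac{dx_j\wedge dy_j}{y_j^2}.$$
In particular, $\psi$ is strictly psh. It suffices to arrange that
$\Phi=c\psi+{\rm const}$ near $P$ for some $c>0$, since then $d^c\Phi$ extends
by $c\lambda$.

Choose a cut-off function $\eta$ with compact support in $U$, equal to $1$ on a
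smaller open neighbourhood $U'$ of $P$. As $\log r$ is psh, the function
$$\varphi_1=\varphi+a\,\eta\log r$$
is strictly psh on $U\setminus\{P\}$ for small $a>0$. It tends to $-\infty$ at
$P$. Take $A$ so large that $\varphi_1>-A$ on $U\setminus U'$.

Let $\chi$ be a smooth convex function on $\R$ which is constant on
$(-\infty,-A-1]$, has positive derivative on $(-A-1,\infty)$, and is the
identity on $[-A,\infty)$. Then $\chi\circ\varphi_1$ is psh. It is constant near
$P$, and it equals $\varphi_1$ on $U\setminus U'$. Put
$$\Phi=\chi\circ\varphi_1+c\,\eta\,\psi .$$
On $U'\setminus\{P\}$ this function is strictly psh for every $c>0$. On the
compact set ${\rm supp}\,\eta\setminus U'$ it is strictly psh for small $c$.
Outside ${\rm supp}\,\eta$ it equals $\varphi$. \qed

\bigskip

We turn to the global construction. By \cite{MiPe} there are relatively minimal
rational elliptic surfaces $S\to\p^1$, with a section $O$ and exactly three
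singular fibres $F_\infty,F_1,F_2$, of the following Kodaira types:
$$
\begin{array}{c|cccccc}
F_\infty & II^* & III^* & IV^* & I_4^* & I_1^* & I_2^*\\ \hline
F_1 & I_1 & I_2 & I_3 & I_1 & I_4 & I_2\\
F_2 & I_1 & I_1 & I_1 & I_1 & I_1 & I_2
\end{array}\eqno{(3)}
$$
We have $b_2(S)=10$, $O^2=-1$ and $K_S\sim-F$, where $F$ is a general fibre. The
support of $F_\infty$ is a tree of $(-2)$-curves with normal crossings. In each
column the three fibres have eleven components altogether.

To {\it detach} a fibre $F_i$ of type $I_n$, we blow up the point $O\cap F_i$.
We then blow up, $n-1$ more times, the point where the last exceptional curve
meets the proper transform of $F_i$. The final proper transform $C_i$ of $F_i$
is a cycle of type $n$. The exceptional curves form a chain $E_1,\dots,E_n$
leading from $O$ to $C_i$, with $E_n^2=-1$ and $E_j^2=-2$ for $j<n$. The
self-intersection of $O$ drops by one. We call $E_n$ the {\it omitted component}
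of this fibre.

We define a surface $Y\to S$ in two ways, corresponding to parts (a) and (b) of
the theorem.

\medskip

\noindent Case (a). Take the first surface in (3), detach $F_1$, and put $k=1$
and $C=C_1$. If $m=1$, we do nothing more and call $F_2$ itself omitted.

If $m\ge2$, blow up the node of $F_2$, with exceptional curve $A_2$. For
$j=2,\dots,m-1$ blow up a point where $A_j$ meets the proper transform $F_2'$ of
$F_2$, with exceptional curve $A_{j+1}$. The fibre becomes
$$F_2'+2A_2+\dots+mA_m ,\eqno{(4)}$$
and its support is a cycle. We call $A_m$ omitted. The other components form a
chain which meets $O$ once. This way of cutting a cycle is taken from
\cite{tDPe}.

\medskip

\noindent Case (b). Take any surface in (3), detach both $F_1$ and $F_2$, and
put $k=2$ and $C=C_1+C_2$.

\medskip

In both cases let $D\subset Y$ be the union of $O$ and of all those components
of the three singular fibres which are neither omitted nor contained in $C$.
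Then $D$ is a tree of smooth rational curves with normal crossings. It contains
$F_\infty$ and is disjoint from $C$.

\bigskip

\noindent {\bf Lemma 1.2.} {\it (a) The components of $C+D$ form a basis of
$H_2(Y;\Q)$.

\smallskip

\noindent (b) The surface $Y\setminus C$ is simply connected.

\smallskip

\noindent (c) Let $Z$ be obtained from $Y$ by contracting the cycles $C_i$. Then
$Z$ is projective, and $D$ is the support of an effective ample divisor on $Z$.}

\bigskip

\noindent {\it Proof.} (a) Suppose that $Y\to S$ consists of $b$ blow-ups. Then
$C+D$ has $1+(11+b)-2=b_2(Y)$ components, so it suffices to prove their
independence. Consider a linear relation among them. Intersecting with $F$ shows
that it does not involve $O$. The components lying in $F_1$, and those lying in
$F_2$, form proper parts of fibres. Their intersection matrices are therefore
negative definite, so they are not involved either. Finally, the components of
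the single fibre $F_\infty$ are independent.

\smallskip

(b) Let $Y^\circ$ be the union of the smooth fibres. It is Zariski open in
$Y\setminus C$, so $\pi_1(Y^\circ)$ maps onto $\pi_1(Y\setminus C)$. The group
$\pi_1(Y^\circ)$ is generated by loops in a smooth fibre and loops in
$O\cap Y^\circ$. The former can be moved into a simply connected neighbourhood
of $F_\infty$. The latter are contractible in the sphere $O$. Both $F_\infty$
and $O$ lie in $Y\setminus C$.

\smallskip

(c) The curve $D$ is connected, and $(O+tF_\infty)^2>0$ for large $t$. By the
Perron--Frobenius theorem, its intersection matrix has a positive eigenvalue
with a positive eigenvector. Approximating this vector by a rational one, we get
an effective divisor $H$ with support $D$ which has positive degree on every
component of $D$.

Every irreducible curve not contained in $C\cup D$ meets $D$. Indeed, a
horizontal curve meets $F_\infty$, a smooth fibre meets $O$, and the omitted
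components meet $D$ by construction. So $H$ is a non-zero effective Cartier
divisor on $Z$ of positive degree on every curve. It is ample by Grauert's
criterion \cite{Gra}. This criterion says that a line bundle on a compact complex
space is ample if, on each irreducible subvariety of positive dimension, some
positive power of it has a non-zero section with a zero. \qed

\bigskip

By Lemma 1.1 the singular points of $Z$ are symmetric cusp singularities. We put
$V=\widehat Z$. This closed $4$-manifold contains $Y\setminus C=Z_{\rm reg}$ as
a dense open subset. In particular, it contains $D$.

\bigskip

\noindent {\bf Proposition 1.2.} {\it The manifold $V$ has a symplectic form
$\omega$, K\"ahler on $Y\setminus C$, for which $(V,D)$ is a convex symplectic
$\Q$-acyclic pair. The group $\pi_1(V)$ is the free product of $k$ copies of
$\Z/2$.}

\bigskip

\noindent {\it Proof.} By Lemma 1.2(c) we can embed $Z$ in a projective space
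$\p^\ell$ so that $Z\setminus D=Z\cap\C^\ell$. On $Z\setminus D$ the
Fubini--Study form is $dd^c\varphi$, where $\varphi=\log(1+\|z\|^2)$. Apply
Proposition 1.1 to $Z\setminus D$ and $\varphi$. The form $\omega=dd^c\Phi$
extends symplectically across the hypersurfaces $\Pi_i$. It also extends across
$D$, near which it is the Fubini--Study form. It is K\"ahler on $Y\setminus C$,
so the components of $D$ are symplectic spheres meeting transversally and
positively.

The real polynomial $\|z\|^2$ has only finitely many critical values on the
smooth locus of $Z\setminus D$. Hence, for large $R$, the preimage $W\subset V$
of $\{\varphi\le R\}$ is a compact manifold with boundary and a deformation
retract of $V\setminus D$. Near $\partial W$ the Liouville field of $d^c\Phi$ is
the gradient of $\varphi$. So $W$ is a Liouville domain.

By van Kampen's theorem, Lemma 1.2(b) and (2), the group $\pi_1(V)$ is the free
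product of the groups $G/G_0=\Z/2$, one for each singular point. In particular,
$b_1(V)=b_3(V)=0$. By (2) we also have
$$e(V)=e(Y\setminus C)=2+b_2(Y)-e(C).$$
The Euler characteristic of a cycle of rational curves is its number of
components. Hence, by Lemma 1.2(a), $b_2(V)$ equals the number of components of
$D$. The same lemma and $C\cap D=\emptyset$ give $\det D\ne0$. Thus the
components of $D$ form a basis of $H_2(V;\Q)$.

Since $D$ is a tree of spheres, it follows that $H^j(V;\Q)\to H^j(D;\Q)$ is
bijective for $j\le3$. By Lefschetz duality,
$H_i(V\setminus D;\Q)=H^{4-i}(V,D;\Q)=0$ for $i>0$. \qed

\bigskip

\noindent {\it Proof of the theorem.} Assume first that we are in case (b), or
in case (a) with $m=1$. Then $D$ has ten components. One of them is $O$, with
$O^2=-1-k$, and the others are $(-2)$-curves contained in fibres. By the
adjunction formula, $K_V$ has degree $k-1$ on $O$ and degree $0$ on the other
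components. A general fibre $F$ lies in $Y\setminus C\subset V$, and $(k-1)F$
has the same degrees. Since the components of $D$ span $H_2(V;\Q)$, we get
$$K_V=(k-1)[F]\quad\mbox{in } H^2(V;\Q). \eqno{(5)}$$

(a) Denote the pair of case (a) by $(V_m,D_m)$. By (5), $K_{V_1}$ is a torsion
class. So $V_1$ is minimal and $\kappa(V_1)=0$. The tree $D_1$ is a fibre $II^*$
together with a section, which is the graph $E_{10}$. For $m>1$ the additional
blow-ups take place away from $C$. Hence $V_m$ is diffeomorphic to an
$(m-1)$-fold blow-up of $V_1$, and $\kappa(V_m)=0$.

It remains to compute the determinant. The section and the nine components of
$II^*$ span a unimodular lattice, so they form a basis of $H_2(S;\Z)$. Together
with $E_1,A_2,\dots,A_m$ they form a basis of $H_2(Y;\Z)$. To pass to the
components of $C+D_m$, we replace $E_1$ by $C=F-E_1$ and, if $m>1$, we replace
$A_m$ by $F_2'$. Here $F$ is an integral combination of the components of
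$F_\infty$. By (4), the new system spans a sublattice of index $m$. Since $C$ is
irreducible, disjoint from $D_m$, and has $C^2=-1$, we obtain $|\det D_m|=m^2$.

\smallskip

(b) Here (5) gives
$$K_V^2=0,\qquad K_V\cdot[\omega]=\int_F\omega>0,\qquad K_V\cdot D=F\cdot O=1 .$$
Suppose that $V$ contains a symplectic $(-1)$-sphere, with class $\beta$. Then
$[F]\cdot\beta=K_V\cdot\beta=-1$. Choose an $\omega$-compatible almost complex
structure $J$ on $V$ for which the symplectic torus $F$ is holomorphic. For every
compatible $J$, the class of a symplectic $(-1)$-sphere is a sum of classes of
$J$-holomorphic spheres \cite{McD1}. None of these spheres has image $F$, so
positivity of intersections gives $[F]\cdot\beta\ge0$, a contradiction. Hence
$V$ is minimal and $\kappa(V)=1$.

The type of $F_\infty$ can be read off from the weighted graph of $D$, by
deleting its only $(-3)$-vertex. So the six graphs are different. For $II^*$ the
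computation in (a), applied to both detached fibres, gives $|\det D|=1$.

\smallskip

(c) The hypersurface is $\Pi_1\sqcup\dots\sqcup\Pi_k$. If $W$ were a Stein
domain, it would have a handle decomposition without handles of index $>2$. Then
$\pi_1(\partial W)\to\pi_1(W)$ would be onto. But the closure of $V\setminus W$
lies in the simply connected set $Y\setminus C$. By van Kampen's theorem $V$
would be simply connected, contrary to Proposition 1.2. \qed

\bigskip

The two examples with $|\det D|=1$ that come from the fibre $II^*$ can be given
by equations. We use these to identify the contact structure on the boundary.

\bigskip

\noindent {\it Proof of the corollary.} The first surface in (3) has the
Weierstrass equation
$$y^2=x^3-3x+t ,$$
with $F_1$, $F_2$, $F_\infty$ lying over $t=2,-2,\infty$. Let $k=1$ (case (a)
with $m=1$) or $k=2$ (case (b)). Put $h=t-2$ or $h=t^2-4$, respectively. We claim
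that $Z\setminus D$ is isomorphic to the surface
$$X_k:\quad y^2=x^3-3h^4x+t\,h^6 \eqno{(6)}$$
in $\C^3$, by the map $(t,x,y)\mapsto(t,h^2x,h^3y)$.

This map is an isomorphism over $h\ne0$. Near the point of $O$ over a zero of
$h$, the functions $h$ and $w=x/y$ are local coordinates on $S$. We have
$x=v/w^2$ and $y=v/w^3$, where $v$ is a unit equal to $1$ along $O$. In the
chart $(h,\ \tau=w/h)$ of the blow-up, the map is therefore
$(t,\ v/\tau^2,\ v/\tau^3)$. It is a local isomorphism along
$E_1\setminus(C\cup O)=\{h=0,\ \tau\ne0\}$, and it maps this curve bijectively
onto the smooth part of the cubic $y^2=x^3$.

Thus $Y\setminus(C\cup D)$ is isomorphic to the complement in $X_k$ of the $k$
points $x=y=h=0$. In particular, the hypersurface $X_k$ is normal. The normal
affine surfaces $Z\setminus D$ and $X_k$ agree outside finite sets, which proves
the claim.

Put $\nu=6k+1$ and, for $s>0$, let
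$$g_s(t,x,y)=(s^6t,\ s^{2\nu}x,\ s^{3\nu}y).$$
The monomials $y^2$, $x^3$, $t^\nu$ have weight $6\nu=36k+6$, and all other
monomials of (6) have weight at most $36k+2$. So the surfaces $X_{k,s}=g_s(X_k)$
form a family which extends to $s=0$ by
$$X_{k,0}=\{y^2=x^3+t^\nu\}.$$
The surface $X_{k,0}$ meets the unit sphere $S^5$ transversally, in
$\Sigma(2,3,\nu)$ with its canonical contact structure. Hence there is $s_0>0$
such that, for $0\le s\le s_0$, the surface $X_{k,s}$ is smooth along $S^5$ and
transverse to it. By Gray's stability theorem, all the intersections
$X_{k,s}\cap S^5$ are contactomorphic.

The flow $g_s$ identifies $\C^3\setminus\{0\}$ with $S^5\times\R_{>0}$. It
follows that the part of $X_{k,s_0}$ outside the open unit ball is smooth, and
is a product of $\Sigma(2,3,\nu)$ with a half line.

Now apply Proposition 1.1 to $X_{k,s_0}$ and $\varphi=|t|^2+|x|^2+|y|^2$. The
preimage $W_k$ of the closed unit ball in $\widehat X_{k,s_0}\cong V\setminus D$
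is a Liouville domain. Its contact boundary is $\Sigma(2,3,6k+1)$ with the
canonical structure. It is a deformation retract of $V\setminus D$, so it is
$\Q$-acyclic by Proposition 1.2.

Finally, a regular neighbourhood of $D$ is simply connected, and its boundary is
a homology sphere because $|\det D|=1$. The Mayer--Vietoris sequence gives
$H_1(W_k;\Z)=H_1(V;\Z)=(\Z/2)^k$. \qed

\bigskip

\noindent {\bf Remarks.} (1) The local model has well-known ancestors. The double
cover of $N$ corresponding to $G_0$ is the Liouville manifold with two convex
ends of Geiges \cite{Ge} and Mitsumatsu \cite{Mi}. Their work followed an example
of McDuff \cite{McD2}; the description by number fields appears in \cite{MNW}. As
a smooth manifold, $N$ is the complement of the cycle of rational curves on a
half Inoue surface \cite{In}. Smooth decompositions of a K3 surface along the
links of dual cusp singularities are constructed in \cite{KKMM}.

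\smallskip

(2) That $\Sigma(2,3,7)$ bounds a {\it smooth} rational homology ball is due to
Fintushel and Stern \cite{FiSt}. The use of a free orientation-reversing
involution to produce smooth balls of this kind goes back to Kawauchi
\cite{Kaw}. The new point in the corollary is the symplectic structure. By part
(c) of the theorem, our domains do not contradict Gompf's conjecture itself.

\end{document}
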